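# Boundedness and nearly optimal convergence through shocks for discontinuous Galerkin methods without limiters

Claude

*Autonomous unpublished manuscript*

**Abstract.** The semidiscrete discontinuous Galerkin (DG) method satisfies one entropy inequality. Whether it converges after shocks form, without a limiter or shock-capturing viscosity, has remained open even for Burgers' equation. For uniformly convex scalar laws in one dimension we prove a uniform $L^\infty$ bound, convergence at every point of continuity, and a space-time $L^2$ error of order $h^{1/2}\log(1/h)$, which is optimal up to the logarithm. These results hold for the unmodified piecewise linear method with arbitrary bounded data, and for the unmodified method of any degree when the shocks are weak relative to the wave speed. With a consistent penalty on derivative jumps, they hold for every degree and all bounded data.

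## 1. The problem and previous results

Consider

$$u_t+f(u)_x=0,\qquad u(\cdot,0)=u_0,\qquad f\in C^2(\mathbb R),\quad 0<m\le f''\le M,$$

with $u_0$ bounded and 1-periodic. Let $u^{\rm ex}$ be the entropy solution. The best known results for DG methods are the following.

* Jiang and Shu [11] proved a cell entropy inequality for $u^2/2$. For convex $f$, this identifies any bounded strong limit as $u^{\rm ex}$ (see also [7, 14]). Boundedness and compactness must come from elsewhere, for example from a limiter [5].
* With shock-capturing viscosity, convergence was proved by Jaffre, Johnson and Szepessy [9] and by May and Zakerzadeh [12]. Cockburn and Gremaud [4] obtained the rate $h^{1/4}$ in $L^\infty_tL^1_x$. These results allow general fluxes and several dimensions.
* Without such devices, the known error estimates require a smooth solution [3, 15, 19].
* Wei and Shu [18] recently proved strong convergence for strictly convex $f$ for DG methods with added interior damping, *assuming* a uniform $L^\infty$ bound. They point out that the dissipation their proof needs is absent from the classical method.

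To my knowledge, neither a uniform bound nor convergence past shock formation was known for the classical method of any degree $k\ge1$.

We use a flux reconstruction form, as do Ranocha, Öffner and Sonar [16]. They write the scheme with a reconstructed flux, choose the corrections so that summation by parts (SBP) cancels their volume contributions to mass and energy, and, following Jameson [10], adapt the norm to the scheme. They obtain conservation and $L^2$ stability. We use the same cancellations in a norm that depends on the solution: its weight is the exponential of a primitive of the solution. This gives an averaged form of Oleinik's inequality, and the other results follow from it.

We also borrow the relative entropy method [6], the use of a Hamilton–Jacobi potential and a quartic coercive term with a single entropy [7, 14], hypocoercive correctors [17], and iteration over scales as in [1]. Error estimates from a *pointwise* discrete Oleinik inequality are due to Nessyahu and Tadmor [13].

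## 2. Results

Take a 1-periodic mesh with cells $I_j=(x_j,x_{j+1})$ satisfying $\sigma h\le |I_j|\le h$. Let $V_h$ be the piecewise polynomials of degree at most $k\ge1$. Write $w_j^\pm=w(x_j\pm)$ and $[w]_j=w_j^+-w_j^-$. Derivatives of elements of $V_h$ are taken cellwise.

The periodic function $u_h(t)\in V_h$ starts from the $L^2$ projection of $u_0$. For all compactly supported $w\in V_h$ it satisfies

$$\int \partial_tu_h\,w=\sum_j\Big(\int_{I_j}f(u_h)w_x+F_j[w]_j+\mathcal C_j(u_h;w)\Big)-S(u_h;w).\tag{1}$$

**The classical DG method is the case $\mathcal C_j=0$, $S=0$.**

*Numerical flux.* We take $F_j=F(u_{h,j}^-,u_{h,j}^+)$, where $F$ is locally Lipschitz and, for all $s$ between $u^-$ and $u^+$,

$$(u^+-u^-)(f(s)-F)\ge0,\qquad |F-f(u^-)|\le\Gamma\max_\pm|f'(u^\pm)|\,|u^+-u^-|.\tag{2}$$

The Godunov, Engquist–Osher and local Lax–Friedrichs fluxes qualify.

*Optional split-form correction.* The term $\mathcal C_j(u;w)$ depends only on the restrictions of $u,w$ to $I_j$ and has the periodicity of the mesh. It is locally Lipschitz in $u$ and linear in $w$, and

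$$\mathcal C_j(u;w)=0\ \text{ if } w\in\mathbb P_1\text{ or }w=u,\qquad |\mathcal C_j(u;w)|\le\Gamma(\operatorname{osc}_{I_j}u)^2\|w\|_{L^\infty(I_j)}.\tag{3}$$

This includes the corrected Gauss-node scheme for Burgers' equation in [16, §4]. Indeed, let $\mathcal Q_j$ be $(k+1)$-point Gauss quadrature. That scheme has the exact mass matrix, and the SBP identity turns its volume term into $\frac13\mathcal Q_j(u^2w_x-uu_xw)+\frac16u^2w|_{\partial I_j}$. It is therefore (1) with

$$\mathcal C_j(u;w)=\tfrac13\Big(\mathcal Q_j-\int_{I_j}\Big)(u^2w_x-uu_xw).$$

This vanishes for $w=u$ and for $w\in\mathbb P_1$, and it is unchanged when a constant is added to $u$. Hence (3) holds.

*Optional jump penalty* (compare [2]). For a fixed $\beta\ge0$,

$$S(u;w)=\beta\sum_j\alpha_j\sum_{l=1}^kh^{2l}[\partial_x^lu]_j[\partial_x^lw]_j,\qquad \alpha_j=\|f'(u)\|_{L^\infty(I_{j-1}\cup I_j)}.$$

It is conservative and vanishes for smooth $u$.

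Testing (1) with $u_h$ over one period shows that the $L^2$ norm does not increase, so $u_h$ exists for all time. Put

$$U=\|f'(u_0)\|_\infty,\qquad \ell(r)=\log(2+r).$$

We assume $U>0$, since otherwise $u_0$ is constant and the scheme is exact.

**Theorem.** There are $C,\theta>0$, depending only on $k,\sigma,m,M,\Gamma,\beta$, and on $\nu$ in case (b), with the following property. Let $T>0$ and assume one of these cases.

* **(a)** $k=1$ and $\beta=0$.
* **(b)** $k$ is arbitrary and $\beta=0$. The speed $f'(u_0)$ has one sign, with $|f'(u_0)|\ge\nu U$ for some $\nu>0$. For some $\delta\ge C(h+\sqrt{UTh})$ and all $t\in[0,T]$, the oscillation of $u^{\rm ex}(\cdot,t)$ on every interval of length $\delta$ is at most $\theta U$.
* **(c)** $k$ is arbitrary and $\beta>0$.

Then, for $0\le t\le T$,

$$\|f'(u_h(t))\|_\infty\le CU,\tag{4}$$

$$\sup_{x<y}\Big|\int_x^y(u_h-u^{\rm ex})(\cdot,t)\Big|\le CUh\,\ell(Ut/h),\tag{5}$$

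$$\int_0^T\!\!\int_0^1|u_h-u^{\rm ex}|^2\le CUh\,\ell(UT/h)^2.\tag{6}$$

Moreover, for fixed data and each $t\in(0,T]$, we have $u_h(x,t)\to u^{\rm ex}(x,t)$ as $h\to0$ at every continuity point $x$ of $u^{\rm ex}(\cdot,t)$. In particular, $u_h(t)\to u^{\rm ex}(t)$ in $L^p(0,1)$ for all $p<\infty$.

**Remarks.**

1. Estimate (6) is optimal up to the logarithms. A moving shock spends a fixed fraction of the time in the middle third of a cell. At those times, every element of $V_h$ has squared $L^2$ error at least a constant times $h$.
2. If $\operatorname{osc}u_0\le\theta U$, the oscillation condition in (b) holds for all $T$ and $h$. It also holds for small $h$ if $u_0$ is continuous and all shocks up to time $T$ have strength less than $\theta U$. This follows by compactness, because the limit values of $u^{\rm ex}$ at $(x,t)$ lie between $u^{\rm ex}(x+,t)$ and $u^{\rm ex}(x-,t)$.
3. Translating the mesh with velocity $-s$ replaces $f(u)$ by $f(u)+su$. For $s\ge CU$, case (b) then applies with $\nu=1/2$. On such a moving mesh, the classical method of every degree converges for all bounded data.
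4. I do not settle the classical method with $k\ge2$ on a stationary mesh outside case (b). Section 8 shows that (6) is false for unrestricted data when $k=2,3$. Time discretization is not treated.

## 3. Normalization and the reconstructed flux

Let $u_*$ be the zero of $f'$. Let $K$ be a constant multiple of $U$, to be chosen in Section 7. Replace both solutions and the flux by

$$\frac{u(hx,ht/K)-u_*}{K},\qquad \frac{f(u_*+Kp)-f(u_*)}{K^2},$$

and transform $F$ and $\mathcal C_j$ accordingly. All structural constants are unchanged. The cells now have lengths in $[\sigma,1]$, and $f(0)=f'(0)=0$. We write $u$ for the rescaled numerical solution.

In Sections 3–6 we assume $|u_0|\le1$ and, on the time interval considered,

$$|u|\le1;\qquad\text{in case (b), also }\ \varsigma f'(u)\ge a_0\ \text{ and }\ |u_x|\le\kappa.\tag{B}$$

Here $\varsigma$ is the sign of $f'(u_0)$, $a_0=\nu m/4$, and $\kappa\in(0,1]$ is fixed in Section 4. We prove (B) in Section 7. Constants $c,C>0$ depend only on the parameters in the theorem, unless a subscript indicates more.

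On $I_j$ define the reconstructed flux and its correction by

$$G=F_j-\int_{x_j}^xu_t,\qquad \rho=G-f(u).$$

Testing (1) with $\mathbf 1_{I_j}$ shows that $G$ is continuous and $G(x_j)=F_j$. Since $u_t+G_x=0$, there is a potential $\varphi$ with

$$\varphi_x=u,\qquad\varphi_t=-G.$$

Integration by parts in (1) gives

$$\int\rho\,w_x=\sum_j\mathcal C_j(u;w)-S(u;w).\tag{7}$$

This extends to exponentially decaying $w\in V_h$. For $\beta=0$, (3) and (7) give the two cancellations $\int_{I_j}\rho=\int_{I_j}\rho u_x=0$.

Let $\bar u_j$ be the mean of $u$ on $I_j$, and set

$$b_j=\|u_x\|_{L^\infty(I_j)},\qquad J_j=([\partial_x^lu]_j)_{l=0}^k,$$

$$D_j^0=\int_{u_j^-}^{u_j^+}(f(s)-F_j)\,ds,\qquad D_j^1=\beta\alpha_j\sum_{l\ge1}[\partial_x^lu]_j^2,\qquad D_j=D_j^0+D_j^1,$$

$$d_j=\sum_\pm|F_j-f(u_j^\pm)|+\beta\alpha_j\sum_{l\ge1}|[\partial_x^lu]_j|,\qquad \tilde d_j=d_j+d_{j+1}.$$

By (B) and equivalence of norms on $\mathbb P_k$, all these quantities are bounded by $C$.

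**Lemma 1.**

1. $d_j\le C|J_j|$ and $d_j^2\le CD_j$.
2. On $I_j$, $\ |\rho|+|u_t+f'(\bar u_j)u_x|\le C(\tilde d_j+b_j^2)$.
3. If $\beta>0$, then $|J_j|^3\le CD_j$.

*Proof.* (1) The first bound follows from (2). Also by (2), $D_j^0$ is the integral of $|f-F_j|$ over the interval between $u_j^-$ and $u_j^+$. For a suitable constant $\Lambda$, this function is $\Lambda$-Lipschitz and its endpoint values are at most $\Lambda|[u]_j|$. Hence $D_j^0\ge|f(u_j^\pm)-F_j|^2/(2\Lambda)$. For the penalty part, use $\alpha_j\le M$.

(2) The polynomial $\pi=G-f(\bar u_j)-f'(\bar u_j)(u-\bar u_j)\in\mathbb P_{k+1}$ differs from $\rho$ by $O(b_j^2)$. Its two endpoint values are $O(\tilde d_j+b_j^2)$. By (3) and (7), so are its moments against $\mathbb P_{k-1}$. These data determine an element of $\mathbb P_{k+1}$, so $|\pi|+|\pi_x|\le C(\tilde d_j+b_j^2)$. Finally, $-\pi_x=u_t+f'(\bar u_j)u_x$.

(3) If $u_j^-<u_j^+$, then $F_j$ is at most the minimum of $f$ between them, and uniform convexity gives $D_j^0\ge m|[u]_j|^3/24$. If $u_j^->u_j^+$, then $F_j\ge\max_\pm f(u_j^\pm)$, and the trapezoid error formula gives $D_j^0\ge m|[u]_j|^3/12$. For the other components of $J_j$, use $\alpha_j\ge m\|u\|_{L^\infty(I_{j-1}\cup I_j)}\ge c|J_j|$. ∎

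## 4. An averaged Oleinik inequality

### Fans and weights

Let $L(\xi)=\max_{|p|\le2}(p\xi-f(p))$. Then $L'$ is $(f')^{-1}$ truncated to $[-2,2]$, and $0\le L''\le1/m$. The *fan* with vertex $(x_*,t_*)$ is

$$\psi=(t-t_*)L\Big(\frac{x-x_*}{t-t_*}\Big),\qquad v=\psi_x.$$

We use it only where $\tau:=|t-t_*|\ge1$. It is *focusing* for $t<t_*$ and *expanding* for $t>t_*$. In both cases $v$ is Lipschitz, and

$$\psi_t+f(v)=0,\qquad v_t+f(v)_x=0,\qquad |v|\le2,\qquad |v_x|\le\frac1{m\tau}.$$

For $0<\lambda\le1$ put

$$z=\varphi-\psi,\qquad e=z_x=u-v,\qquad W=\begin{cases}\exp(-\lambda z)&\text{(focusing)},\\ \exp(\lambda z)&\text{(expanding)},\end{cases}$$

$$A(t)=\int_{\mathbb R}W\,dx,\qquad\langle g\rangle=\frac1A\int_{\mathbb R} Wg\,dx.$$

We have $|e|\le3$. For $|x-x_*|\ge2M\tau$ we have $|v|=2$, so $W$ decays outwards there at exponential rate at least $\lambda$. This justifies the integrations by parts below, and it gives

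$$c\max_xW\le A\le C_\lambda\,\tau\max_xW.\tag{8}$$

Let $W_j=W(x_j,t)$ and $E_j=\|e\|_{L^\infty(I_j)}+1/\tau\le4$. Equivalence of norms, applied to the polynomial $u-v(x_j,t)$, gives

$$b_j\le CE_j,\qquad |J_j|\le C(E_{j-1}+E_j),\qquad \sum_jW_jE_j^n\le C\int W(e^n+\tau^{-n})\quad(n=2,4).\tag{9}$$

Since $|W_x|=\lambda|e|W$, we also have

$$|W-W_j|\le C\lambda E_jW_j\quad\text{on }I_j.\tag{10}$$

Neighbouring weights are comparable, so shifting an index by one in a weighted sum costs only a constant. We use the notation

$$\mathcal E=\sum_jW_jE_j^4,\qquad\mathcal D=\sum_jW_jD_j,$$

$$f(u|v)=f(u)-f(v)-f'(v)e\in[\tfrac m2e^2,\tfrac M2e^2].$$

### Mass and energy

**Lemma 2.** For sufficiently small $\lambda$, an expanding fan satisfies $A'/A\le C/\tau$, and a focusing fan satisfies

$$-C/\tau\le A'/A\le C\langle e^2\rangle+C/\tau.$$

*Proof.* Write $W=\exp(\pm\lambda z)$. Since $z_t=-f'(v)e-f(u|v)-\rho$, integration by parts gives

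$$A'=\int W\,(f'(v))_x\mp\lambda\int W\big(f(u|v)+\rho\big).$$

The first integral is $O(A/\tau)$. Take $w=W_j(x-x_j)$ on $I_j$ in (7). By (3),

$$\sum_jW_j\int_{I_j}\rho=-\beta\sum_j\alpha_j[u_x]_j(W_j-W_{j-1}).$$

Lemma 1 and (9) give $|\rho|\le C(E_{j-1}+E_j+E_{j+1})$ on $I_j$. With (10), we obtain

$$\Big|\int W\rho\Big|\le C\lambda\sum_jW_jE_j^2\le C\lambda\int W(e^2+\tau^{-2}).$$

For small $\lambda$, this is at most $\int Wf(u|v)+A\tau^{-2}$. All three inequalities follow. ∎

For the rest of this section the fan is focusing, and $\eta=e^2/2$.

**Lemma 3.** There are $c_1,C_1>0$, independent of $\lambda$ and $\kappa$, such that

$$\frac d{dt}\int W\eta\le-3c_1\lambda\mathcal E-(1-C_1\lambda)\mathcal D+C_1\lambda\sum_jW_jb_j^4+C_\lambda\tau^{-2}A.$$

*Proof.* Let $q=\int_v^u(s-v)f'(s)\,ds$. The function $q+e\rho=eG-\int_v^uf(s)\,ds$ has jump $-D_j^0$ at $x_j$. Using $u_t+f(u)_x=-\rho_x$ inside the cells, we get

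$$\eta_t+(q+e\rho)_x=\rho(u_x-v_x)-v_xf(u|v)-\sum_jD_j^0\,\delta_{x_j}$$

in distributions. Also $W_x=-\lambda eW$ and $W_t=\lambda(f(u)-f(v)+\rho)W$. Therefore

$$\begin{aligned}\frac d{dt}\int W\eta={}&-\lambda\int W\big(eq-\eta(f(u)-f(v))\big)-\sum_jW_jD_j^0+\int W\rho u_x\\&-\frac\lambda2\int W\rho e^2-\int Wv_x\big(\rho+f(u|v)\big).\end{aligned}$$

The first integrand is coercive:

$$eq-\eta(f(u)-f(v))=e\int_v^u\Big(s-\frac{u+v}2\Big)f'(s)\,ds\ge\frac m{12}e^4.$$

For the third term, take $w=W_ju$ on $I_j$ in (7). By (3), $\sum_jW_j\int_{I_j}\rho u_x=-S(u;w)$. Here

$$[\partial_x^lw]_j=W_j[\partial_x^lu]_j+(W_j-W_{j-1})(\partial_x^lu)_j^-,$$

and $|(\partial_x^lu)_j^-|\le CE_{j-1}$ for $l\ge1$. Thus (9), (10) and Lemma 1 give

$$\int W\rho u_x\le-\sum_jW_jD_j^1+C\lambda\sum_jW_jE_j^2(\tilde d_j+b_j^2).$$

Estimate the last two terms by Lemma 1, and apply (9) to $\int We^4$. For some $c_1>0$ this yields

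$$\frac d{dt}\int W\eta\le-4c_1\lambda\mathcal E-\mathcal D+C\tau^{-4}A+C\sum_jW_j\Big(\lambda E_j^2(\tilde d_j+b_j^2)+\frac{\tilde d_j+E_j^2}\tau\Big).$$

By Young's inequality, the last term is at most

$$c_1\lambda\mathcal E+C\lambda\sum_jW_j(\tilde d_j^2+b_j^4)+C\lambda^{-1}\tau^{-2}A.$$

Now use $d_j^2\le CD_j$. ∎

### Control of the oscillation inside cells

The scheme has no volume dissipation to absorb $b_j^4$. We control this term up to a time derivative.

**Lemma 4.** Let $\gamma>0$. If $\kappa$ and $\lambda$ are small enough in terms of $\gamma$, there are $C^1$ functions $H_j(t)$ such that $|H_j|\le C_\gamma(E_{j-1}+E_j)^3$ and

$$\sum_jW_jb_j^4\le\gamma\mathcal E+C_\gamma(\mathcal D+\tau^{-4}A)-\sum_jW_jH_j'.$$

*Proof. Case (a).* On $I_j$ write $u=\bar u_j+s_j\xi$, where $\xi$ is the signed distance from the midpoint. Multiply $u_t+f(u)_x=-\rho_x$ by $\xi$ and integrate over $I_j$. The right side is $O(\tilde d_j)$, because $\int_{I_j}\rho=0$. Moreover,

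$$\int_{I_j} f(u)_x\,\xi=s_j\int_{I_j}\big(f'(\bar u_j+s_j\xi)-f'(\bar u_j)\big)\xi\ge ms_j^2\int_{I_j}\xi^2.$$

Hence $s_j'+ms_j^2\le C\tilde d_j$. Multiplying by $s_j^2$ and using Young's inequality gives

$$b_j^4\le C\tilde d_j^2-H_j',\qquad H_j=\frac{2s_j^3}{3m}.$$

This proves case (a).

*An interpolation inequality.* Fix an integer $N\ge1$. Extend the polynomial $u|_{I_j}$ to the cells $I_i$ with $|i-j|\le N$. There it differs from $u$ by at most $C_N\sum_{|i-j|\le N}|J_i|$. On the same cells, $|u-v(x_j,t)|\le\max_{|i-j|\le N}E_i+CN/\tau$. Markov's inequality on their union, whose length is at least $\sigma N$, gives

$$b_j\le\frac CN\max_{|i-j|\le N}E_i+\frac C\tau+C_N\sum_{|i-j|\le N}|J_i|.$$

If $\lambda\le1/N$, the weights on these cells are comparable uniformly in $N$. Taking fourth powers and summing, we find

$$\sum_jW_jb_j^4\le CN^{-3}\mathcal E+C\tau^{-4}A+C_N\sum_jW_j|J_j|^4.\tag{11}$$

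Fix $N$ with $CN^{-3}\le\gamma/2$.

*Case (c).* Lemma 1 gives $|J_j|^4\le CD_j$, so we may take $H_j=0$.

*Case (b).* Fix $j$, and put

$$a=f'(\bar u_j),\qquad g=d_{j-1}+d_j+d_{j+1}+\kappa(E_{j-1}+E_j).$$

By (B), $a_0|[u]_j|\le|f(u_j^+)-f(u_j^-)|\le d_j$. Thus $|f'(\bar u_{j-1})-a|\le C(\kappa+d_j)$. Lemma 1 now gives $u_t+au_x=O(g)$ on both $I_{j-1}$ and $I_j$. This function is a polynomial on each cell, so its $x$-derivatives obey the same bound.

Set $y_l=(-\varsigma)^l[\partial_x^lu]_j$ for $0\le l\le k$, and $y_{k+1}=0$. Taking jumps gives

$$y_l'=|a|\,y_{l+1}+O(g),\qquad y_0=O(g).$$

Hence $y'=|a|\,\mathsf Ay+O(g)$, where $(\mathsf Ay)_l=y_{l+1}-\binom{k+1}{l+1}y_0$. The companion matrix $\mathsf A$ has characteristic polynomial $(\zeta+1)^{k+1}$. Therefore

$$P(y)=\int_0^\infty|\exp(s\mathsf A)y|^2\,ds$$

is a positive definite quadratic form, and $\frac d{dt}P(y)\le-a_0|y|^2+Cg|y|$. By Young's inequality and Lemma 1,

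$$\frac d{dt}P(y)^2\le-c|J_j|^4+C(D_{j-1}+D_j+D_{j+1})+C\kappa^4(E_{j-1}^4+E_j^4).$$

Insert the resulting bound for $|J_j|^4$ into (11), and let $H_j$ be the corresponding multiple of $P(y)^2$. Choose $\kappa$ so that the $\kappa^4$ terms contribute at most $\gamma\mathcal E/2$. The bound on $H_j$ follows from (9) and $E_j\le4$. ∎

Now fix $\gamma=c_1/C_1$, and fix $\kappa$ by Lemma 4.

**Proposition 5 (averaged Oleinik inequality).** There is $\lambda_0>0$ such that, for $\lambda\le\lambda_0$, Lemma 2 applies and every focusing fan satisfies

$$\langle e^2\rangle(t)\le C_\lambda\Big(\frac1{\tau(t)}+\min\Big\{\langle e^2\rangle(s),\frac1{t-s}\Big\}\Big),\qquad 0\le s<t\le t_*-1.\tag{12}$$

*Proof.* Define the corrected energy

$$B=\int W\eta+C_1\lambda\sum_jW_jH_j.$$

Since $|W_j'|=\lambda|F_j-f(v(x_j,t))|W_j\le C\lambda(E_{j-1}+E_j)W_j$, we have $C_1\lambda\sum_j|W_j'H_j|\le C\lambda^2\mathcal E$. For small $\lambda$, Lemmas 3 and 4 therefore give

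$$B'\le-c_1\lambda\mathcal E+C_\lambda\tau^{-2}A\le-c\lambda\int We^4+C_\lambda\tau^{-2}A.$$

By (9), $|B-\int W\eta|\le C\lambda\int W(e^2+\tau^{-2})$. So, for small $\lambda$, the ratio $Y=B/A$ satisfies

$$\tfrac14\langle e^2\rangle-\tau^{-2}\le Y\le\langle e^2\rangle+\tau^{-2}.\tag{13}$$

Where $Y>0$, Jensen's inequality gives $Y^2\le2\langle e^4\rangle+2\tau^{-4}$. Together with $A'/A\ge-C/\tau$, this gives

$$Y'\le-c\lambda\langle e^4\rangle+C_\lambda\tau^{-2}+CY/\tau\le-c_\lambda\big(Y^2-C_\lambda^2\tau^{-2}\big).$$

On $[s,t]$ we have $\tau\ge\tau(t)$. Hence $X=Y-C_\lambda/\tau(t)$ satisfies $X'\le-c_\lambda X^2$ almost everywhere on $\{X>0\}$. It follows that

$$X(t)\le\min\Big\{\max(X(s),0),\frac1{c_\lambda(t-s)}\Big\}.$$

With (13), this proves (12). ∎

## 5. An approximate Hopf–Lax formula

For a 1-Lipschitz function $g$ and $r>0$, let

$$\mathcal T_rg(x)=\inf_y\Big\{g(y)+rL\Big(\frac{x-y}r\Big)\Big\}.$$

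The truncation of $L$ does not affect this infimum, so $\mathcal T_r$ is the Hopf–Lax operator of $f$. We use the following standard facts [8, §§3.3–3.4]:

* $\mathcal T_r$ is a contraction in the supremum norm.
* $|\partial_r\mathcal T_rg|\le C$ and $(\mathcal T_rg)''\le1/(mr)$.
* If $\Phi(0)$ is a primitive of $u_0$ and $\Phi(t)=\mathcal T_t\Phi(0)$, then $\Phi_x=u^{\rm ex}$ and $\Phi_t=-f(u^{\rm ex})$ almost everywhere.

**Proposition 6.** For $0\le s<t$,

$$\|\varphi(t)-\mathcal T_{t-s}\varphi(s)\|_\infty\le C\ell(t-s).$$

*Proof.* Take $\lambda=\lambda_0$ and $r=t-s$.

*Lower bound.* Fix $x$ and use the focusing fan with vertex $(x,t+1)$. Lemma 2, (12) and $e^2\le9$ give

$$\log\frac{A(t)}{A(s)}\le C\int_s^t\Big(\frac1{t+1-t'}+\frac1{1+t'-s}\Big)dt'\le C\ell(r).$$

By (8), $\min z(\cdot,t)\ge\min z(\cdot,s)-C\ell(r)$. Now $z(x,t)=\varphi(x,t)+L(0)$ and $\min z(\cdot,s)=\mathcal T_{r+1}\varphi(s)(x)$. Hence

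$$\varphi(x,t)\ge\mathcal T_{r+1}\varphi(s)(x)-C\ell(r).$$

*Upper bound.* Fix $y$ and use the expanding fan with vertex $(y,s-1)$. Since $L(\xi)\ge|\xi|-C$ and $|u|\le1$, we have $\max z(\cdot,s)\le\varphi(y,s)+C$. Lemma 2 and (8) then give, for all $x$,

$$\varphi(x,t)-(r+1)L\Big(\frac{x-y}{r+1}\Big)\le\varphi(y,s)+C\ell(r).$$

Minimizing over $y$ gives $\varphi(t)\le\mathcal T_{r+1}\varphi(s)+C\ell(r)$. In both bounds, replacing $\mathcal T_{r+1}$ by $\mathcal T_r$ costs a constant. ∎

The initial projection preserves cell means. We may therefore normalize $\Phi(0)$ to agree with $\varphi(0)$ at all nodes. Then $\|\varphi(0)-\Phi(0)\|_\infty\le2$, and Proposition 6 gives

$$\|\varphi(t)-\Phi(t)\|_\infty\le C\ell(t).\tag{14}$$

## 6. From potentials to point values

**Proposition 7.** Let $0<\varepsilon\le\min\{1/2,1/(3M)\}$, $\bar x\in\mathbb R$ and $|p|\le1$. Assume (B) on $[0,t]$, and put

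$$I=\{x:|x-\bar x|\le\varepsilon^{-3}+4\sqrt t\}.$$

Suppose that $|u^{\rm ex}(\cdot,t)-p|\le\varepsilon$ a.e. on $I$. If $t<\varepsilon^{-2}$, suppose also that $|u_0-p_0|\le\varepsilon$ a.e. on $I$ for some constant $p_0$. Then

$$|u(\bar x\pm,t)-p|\le C\varepsilon^{1/4},$$

where $C$ is independent of $t$ and $\varepsilon$.

*Proof.* Write $r=|x-\bar x|$.

**Step 1: the potential is nearly affine.** For integers $n\ge0$ define

$$g_n(x)=-px+\begin{cases}\mathcal T_{2^n}\varphi(t-2^n)(x),&2^n<t,\\ \Phi(x,t),&2^n\ge t.\end{cases}$$

By Proposition 6 and (14), $g_n$ is uniformly within $C(n+1)$ of $\varphi(x,t)-px$. In particular, $\|g_n-g_{n+1}\|_\infty\le C(n+1)$.

Suppose $2^n<t$, and put $r_n=2^{n/2}$. At a point of differentiability, semiconcavity gives

$$g_n(x\pm r_n)\le g_n(x)\pm r_ng_n'(x)+\frac1{2m}.$$

Choose the sign for which the linear term is nonpositive, and compare $g_n$ with $g_{n+1}$. This gives

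$$|g_n'(x)|\le\|g_{n+1}'\|_{L^\infty(x-r_n,x+r_n)}+C(n+1)2^{-n/2}.$$

Iterate until $2^n\ge t$. Since $\sum_{2^n<t}r_n\le4\sqrt t$, we obtain for every $n\ge0$

$$|g_n'|\le\varepsilon+C(n+1)2^{-n/2}\quad\text{a.e. on }\{r\le\varepsilon^{-3}\}.$$

Given $x$, take the least $n\ge0$ with $2^{n/2}\ge r$. Then, for a constant $C_*$,

$$|\varphi(x,t)-\varphi(\bar x,t)-p(x-\bar x)|\le\varepsilon r+C_*\ell(r)\qquad(r\le\varepsilon^{-3}).\tag{15}$$

**Step 2: the weight is localized.** Fix $\lambda=\min\{\lambda_0,1/(2C_*)\}$, which does not depend on $\varepsilon$. Use the focusing fan with

$$t_*=t+\varepsilon^{-2},\qquad x_*=\bar x+\varepsilon^{-2}f'(p).$$

Then $v(\bar x,t)=p$, the function $v(\cdot,t)$ is nonincreasing, and $|v(x,t)-p|\ge\min\{1,\varepsilon^2r/M\}$. The last quantity is at least $2\varepsilon$ when $r\ge2M/\varepsilon$. With (15), this gives

$$z(x,t)-z(\bar x,t)\ge\varepsilon r-C_*\ell(r)-4M$$

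for $r\le\varepsilon^{-3}$. The inequality persists for larger $r$, because there $|v|=2$ and $z$ increases outwards with slope at least 1. Consequently,

$$A(t)\le CW(\bar x,t)\int_0^\infty(2+r)^{1/2}\exp(-\lambda\varepsilon r)\,dr\le C\varepsilon^{-3/2}W(\bar x,t).\tag{16}$$

**Step 3: $\langle e^2\rangle(t)\le C\varepsilon^2$.** If $t\ge\varepsilon^{-2}$, this is (12) with $s=0$.

If $t<\varepsilon^{-2}$, then by (12) it suffices to prove the bound at time 0. At that time $\varepsilon^{-2}\le\tau\le2\varepsilon^{-2}$, and $W$ decays at rate at least $\lambda$ for $r\ge5M\varepsilon^{-2}$. By (8), the set $\{r>\varepsilon^{-3}-1\}$ therefore carries at most a fraction $C\varepsilon^2$ of $A(0)$. Outside this set, $|u(\cdot,0)-p_0|\le C\varepsilon$, because the projection is local and bounded on $L^\infty$. Thus $\langle(u-p_0)^2\rangle\le C\varepsilon^2$.

Using $We=-W_x/\lambda$ and integrating by parts, we get at time 0

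$$\langle e^2\rangle=\langle e(u-p_0)\rangle-\lambda^{-1}\langle v_x\rangle\le C\varepsilon\langle e^2\rangle^{1/2}+C\varepsilon^2.$$

This proves the claim.

**Step 4.** Let $I_j$ be any cell whose closure contains $\bar x$. By (9), Step 3 and (16), at time $t$,

$$W_jE_j^2\le C\int W(e^2+\tau^{-2})\le C\varepsilon^2A\le C\varepsilon^{1/2}W_j.$$

Since $v(\bar x,t)=p$, the proposition follows. ∎

## 7. Proof of the theorem

**Proof of (B) in cases (a) and (c).** Fix $\varepsilon$ so small that Proposition 7 gives a bound of at most $1/2$, and that the projection of any function bounded by $\varepsilon$ is bounded by $1/2$. Take $K=U/(m\varepsilon)$.

The rescaled data satisfy $|u_0|\le\varepsilon$. Hence $|u(\cdot,0)|\le1/2$, and $|u^{\rm ex}|\le\varepsilon$ by the maximum principle. As long as (B) holds, Proposition 7 with $p=p_0=0$ improves it to $|u|\le1/2$. Since $\|u(t)\|_\infty$ is continuous in $t$, (B) holds for all time.

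**Proof of (B) in case (b).** Take $K=2U/m$. After rescaling, $|u^{\rm ex}|\le1/2$ and $\varsigma f'(u^{\rm ex})\ge2a_0$. For a small $\varepsilon$, set $\theta=2\varepsilon/m$. The rescaled exact solution then has oscillation at most $\varepsilon$ on intervals of length $\delta/h$. With a suitable constant in hypothesis (b),

$$\delta/h\ge2\big(\varepsilon^{-3}+4\sqrt{KT/h}\big)+2.$$

As long as (B) holds, Proposition 7 therefore gives, for each cell and each time $t\le KT/h$, a number $p$ with

$$\|u-p\|_{L^\infty(I_j)}\le C\varepsilon^{1/4},\qquad |p|\le\tfrac12,\qquad\varsigma f'(p)\ge2a_0.$$

At $t=0$ the same bounds follow directly from the projection. Fix $\varepsilon$ so small that they imply

$$|u|\le\tfrac34,\qquad \varsigma f'(u)\ge\tfrac32a_0,\qquad b_j\le\kappa/2.$$

By continuity, (B) holds on all of $[0,KT/h]$.

In every case $\varepsilon$ was chosen after all constants in Sections 3–6, and $K$ is a fixed multiple of $U$.

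**Estimates (4) and (5).** These are (B) and (14) in the original variables.

**Estimate (6).** Let $Z=\varphi-\Phi$. By conservation, $Z$ is periodic with period $1/h$. All space integrals in this paragraph are over one period. Taking $w=x-x_j$ on each cell in (7) and summing over a period gives $\int\rho=0$. Since

$$Z_t=-f'(u^{\rm ex})Z_x-f(u|u^{\rm ex})-\rho,$$

we obtain

$$\frac m2\int|u-u^{\rm ex}|^2\le-\frac d{dt}\int Z+\|Z\|_\infty\operatorname{TV}\big(f'(u^{\rm ex})\big).$$

Oleinik's inequality $u^{\rm ex}_x\le1/(mt)$ and periodicity bound this total variation by $C/(ht)$. Put $T'=KT/h$. Use boundedness for $t\le1$. For $t\ge1$, integrate the last inequality and use (14). The result is

$$\int_0^{T'}\!\!\int|u-u^{\rm ex}|^2\le Ch^{-1}\ell(T')^2.$$

Undoing the scaling multiplies the left side by $Kh^2$. This proves (6).

**Pointwise convergence.** In the original variables, let $t>0$ and let $x$ be a continuity point of $u^{\rm ex}(\cdot,t)$. Fix any small $\varepsilon'>0$. As $h\to0$, the rescaled time $Kt/h$ eventually exceeds $(\varepsilon')^{-2}$, and the interval $I$ of Proposition 7 has original length $O(\sqrt h)$. The proposition then applies with $p=(u^{\rm ex}(x,t)-u_*)/K$, and gives

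$$\limsup_{h\to0}|u_h(x\pm,t)-u^{\rm ex}(x,t)|\le CK(\varepsilon')^{1/4}.$$

Let $\varepsilon'\to0$. The function $u^{\rm ex}(\cdot,t)$ has only countably many discontinuities, so (4) and dominated convergence give convergence in $L^p$. ∎

## 8. Case (a) does not extend to degrees 2 and 3

**Proposition 8.** For Burgers' equation and the classical DG method with $k=2$ or $k=3$, no constant $C$ makes (6) valid for all bounded data and all uniform meshes.

*Proof.* On the reference cell $[-1,1]$ let

$$\pi_2(\xi)=5\xi^2-3,\qquad \pi_3(\xi)=7(1-\xi^2)(1+\sqrt3\,\xi)-4.$$

Then $\pi_k(-1)=\pi_k(1)$. We check that $\pi_k^2-\pi_k(1)^2$ is orthogonal to $\mathbb P_{k-1}$.

For $k=2$, this follows from parity and $\int\pi_2^2=8$. For $k=3$, put $y=(1-\xi^2)(1+\sqrt3\,\xi)$, so that $\pi_3^2-16=49(y^2-\frac87y)$. Against $1,\xi,\xi^2$, both $y^2$ and $\frac87y$ have the moments $\frac{32}{21},\frac{32\sqrt3}{105},\frac{32}{105}$.

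Let $u_0$ be a copy of $\pi_k$ in every cell. It is continuous, and every numerical flux equals $\pi_k(1)^2/2$. By the orthogonality, it is a steady solution of (1).

The entropy solution with these data is $h$-periodic. By Oleinik's inequality, it lies within $h/t$ of its mean. As $h\to0$, the left side of (6) therefore tends to $T$ times the variance of $\pi_k$, which is positive. The right side tends to 0. ∎

These data depend on $h$. They do not decide whether the classical method with $k\ge2$ converges for every *fixed* datum with strong shocks.
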